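\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\FF{\mathbb F}
\def\cD{\mathcal D}\def\cV{\mathcal V}\def\cW{\mathcal W}\def\cX{\mathcal X}
\def\cM{\mathcal M}\def\cC{\mathcal C}\def\gm{\mathfrak m}\def\gc{\mathfrak c}
\def\sA{\mathsf A}\def\sT{\mathsf T}\def\lo{\mathrm{lo}}\def\hi{\mathrm{hi}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\slp}{sl}
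\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}
\title{Spectral halo for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over $\QQ$ which is split at $p$. We prove that, over the regular part of the boundary of weight space, the eigenvariety attached to a mod $p$ Hecke eigensystem is a disjoint union of spaces finite over weight space. The hypothesis is that the eigensystem occurs with fewer than $p/c$ tame characters, where $c$ depends only on the root datum. For large $p$ this gives the halo decomposition for definite unitary, symplectic and orthogonal groups and for Siegel cusp forms of every genus, with no condition on the level or the residual representation. It also applies to $\GL_n$ over CM fields. When $G(\RR)$ is compact, we compute the degrees of the pieces and show that every overconvergent form has a convergent expansion in forms of finite slope.
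\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The eigencurve of Coleman and Mazur \cite{CM} is complicated over the centre of weight space, but the work of Buzzard and Kilford \cite{BK} suggested that it becomes simple near the boundary. The halo conjecture predicts that it breaks there into pieces finite over weight space, on which the slope is proportional to the valuation of the weight parameter. Liu, Wan and Xiao \cite{LWX} proved this for definite quaternion algebras over $\QQ$. Ren and Zhao \cite{RZ} obtained a decomposition into finite pieces, with bounded slope ratios, for Hilbert modular forms when $p$ is odd and totally split. Their result covers the full eigencurve, for which see also \cite{DY}.

All these groups have semisimple rank one at each place above $p$. Following \cite{AIP2}, Johansson and Newton \cite{JN} extended the eigenvarieties of general groups to a boundary in characteristic $p$. They asked whether every irreducible component meets that boundary, which is a very weak form of the halo conjecture. For definite unitary groups, Ye \cite{Ye} found upper and lower bounds for the Newton polygon and separated the loci of fixed slope ratio over certain regions, but her two bounds do not touch. We know of no decomposition into finite pieces in the literature for a simple group of rank at least two. The goal of this paper is to prove one, by an argument which is uniform in the root datum.

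Let $G$ be a connected reductive group over $\QQ$ which is not a torus and is split over $\QQ_p$. Fix a split model over $\ZZ_p$, a split maximal torus $T$, and a Borel subgroup $B\supset T$ with Iwahori subgroup $I$. Let $\Phi^+$ be the set of roots which do \emph{not} occur in $B$. Let $Q$ be the root lattice and $Q^+$ the monoid generated by $\Phi^+$. A cocharacter $t\in X_*(T)$ which is dominant for $\Phi^+$ gives a Hecke operator $U_t=[It(p)I]$.

A weight is a continuous character $\chi$ of $T(\ZZ_p)$. Fix its restriction $\bar\chi$ to $T(\FF_p)$. Put $\sT_y=\chi(y(1+p))-1$ for $y\in X_*(T)$, and put $\varpi=\sT_{\alpha_0^\vee}$ for a fixed coroot $\alpha_0^\vee$. The \emph{regular boundary} is the open affinoid subspace $\cW$ of the adic weight space defined by
\[
|\sT_y|\le|\varpi|\ \text{ for all }y,\qquad |\sT_{\alpha^\vee}|=|\varpi|\ne0\ \text{ for all coroots }\alpha^\vee,\qquad |p|\le|\varpi|^{3p}.
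\]
It contains points of both characteristics. For $\SL_2$ it is a full boundary annulus together with its point in characteristic $p$.

Fix a neat tame level $K^p$ and a maximal ideal $\gm$, of residue characteristic $p$, of the unramified Hecke algebra. Let $\cX_\gm\to\cW$ be the corresponding part of the extended eigenvariety, formed from cohomology in all degrees. For a point $z$ of $\cX_\gm$ put
\[
\slp_z(t)=\log|U_t(z)|\,/\log|\varpi(z)|.
\]
This is additive in $t$, so it defines a vector $\slp_z\in X^*(T)\otimes\RR$.

Let $\Xi$ be the union of the Weyl orbits of the characters $\omega:T(\FF_p)\to\FF_p^\times$ such that $\gm$ occurs in the cohomology of level $K^pI$ with coefficients in $\omega$. We assume that $\Xi$ is not empty, and put
\[
\xi=|\Xi|,\qquad \Sigma=\{\nu\in Q^+:\bar\chi\nu\in\Xi\}.
\]

\begin{theorem}\label{T:main}
Let $t$ be strictly dominant. There is a constant $c$, depending only on $t$ and the root datum, with the following property. If $p>c\xi$, then $\cX_\gm$ is a countable disjoint union of open and closed subspaces which are finite over $\cW$. For each nonempty one there is $\nu\in\Sigma$ such that all its points $z$ satisfy
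\[
\bigl|\slp_z(t)-(1-\tfrac1p)\pair{\nu,t}\bigr|\le c\xi .
\]
\end{theorem}

When $G(\RR)$ is compact we can decompose the space of forms itself. Let $S$ be the $\gm$-part of the Banach $\mathcal O(\cW)$-module of overconvergent forms, with the norm chosen in \S\ref{S:path}. Let $m(\omega)$ be the dimension of the $\gm$-part of the space of mod $p$ forms of level $K^pI$ and character $\omega$. Let $\mathcal P$ be Kostant's partition function.

\begin{theorem}\label{T:compact}
Assume that $G(\RR)$ is compact. There is a constant $c$, depending only on the root datum, such that for $p>c\xi$ the set $\Sigma$ has a partition into finite subsets $\gc$ with the following properties.
\begin{enumerate}
\item There is an orthogonal Hecke-stable decomposition $S=\widehat{\bigoplus}_\gc S_\gc$.
\item The module $S_\gc$ is free of rank $\sum_{\nu\in\gc}m(\bar\chi\nu)\mathcal P(\nu)$.
\item Every $U_t$ is invertible on $S_\gc$. The eigenvarieties $\cX_\gc$ of the modules $S_\gc$ satisfy $\cX_\gm=\bigsqcup_\gc\cX_\gc$, and $\|\slp_z-(1-\frac1p)\nu\|\le c\xi$ for all $z\in\cX_\gc$ and $\nu\in\gc$.
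\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The set $\Sigma$ is the intersection of $Q^+$ with finitely many cosets of $(p-1)Q$. These cosets take the place of the arithmetic progressions of slopes in rank one.
\item Theorem \ref{T:compact} gives every element of $S$ a convergent expansion in forms of finite slope. This is an analogue of the spectral expansion conjectured by Gouv\^ea and Mazur \cite{GM}, which Loeffler \cite{Lo1} proved for $2$-adic modular functions of level one.
\item Localization at $\gm$ was used to separate slopes for $\GL_2$ in \cite{WXZ}, and it underlies the local ghost theorem of \cite{LTXZ}.
\end{enumerate}
\end{remark}

\subsection{Idea of the proof}
\begin{enumerate}
\item[\textbf{I.}] In \cite{LWX} and \cite{RZ}, classical forms supply points where the Newton polygon touches the Hodge polygon. In higher rank the classical forms are not the forms of smallest slope, so this argument is unavailable. Our proof of Theorems \ref{T:main} and \ref{T:compact} uses no classical forms.
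\item[\textbf{II.}] We attach a norm on overconvergent forms to each point $x$ of the apartment, and view $U_t$ as transport from $x$ to $x+t$. Inside an alcove the transport is diagonal. The basis vectors have weights in $\Sigma$, and one of weight $\nu$ contracts at a rate close to $(1-\frac1p)\pair{\nu,t}$. If $p>c\xi$, these rates have wide gaps.
\item[\textbf{III.}] At a wall, the vectors below a gap must remain transverse to those above it. Modulo $\varpi$ this can fail. The key result, Proposition \ref{P:wall}, is that at most one power of $\varpi$ is lost. The obstruction is a representation of $\SL_2(\ZZ_p)$ in which one tame weight is missing. This forces the first congruence subgroup to act trivially on it, whereas that subgroup detects $\varpi$. A similar loss of one appears in the halo estimates of \cite{LTXZ}.
\item[\textbf{IV.}] The gain inside the alcoves outweighs the loss at the walls, and a fixed point argument splits $U_t$ at every gap.
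\end{enumerate}

\subsection{Applications}
Galois representations bound $\xi$ independently of $p$.

\begin{theorem}\label{T:groups}
In each of the following cases $\xi$ is bounded in terms of the root datum of $G$ alone. Hence Theorem \ref{T:main}, and in the first two cases Theorem \ref{T:compact}, apply for all $p$ above a bound independent of $K^p$ and $\gm$.
\begin{enumerate}
\item $G$ is the restriction of scalars of a totally definite unitary group for a CM field in which $p$ splits completely, and $\gm$ is arbitrary.
\item $G$ is the restriction of scalars of a totally definite form of a symplectic or special orthogonal group, quasi-split at all finite places, $G$ is split at $p$, and $\gm$ is arbitrary.
\item $G=\mathrm{Res}_{F/\QQ}\GL_n$, where $F$ is a CM field of degree at least $8$ which contains an imaginary quadratic field and in which $p$ splits completely, and $\gm$ is non-Eisenstein and decomposed generic.
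\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:siegel}
For every $g\ge1$ there is $c(g)$ such that, for $p>c(g)$ and every tame level, the cuspidal Siegel eigenvariety of genus $g$ is, over the regular boundary, a disjoint union of rigid spaces finite over weight space. On each of them $\slp_z$ is bounded.
\end{theorem}

The next result answers the question of Johansson and Newton in cases (1) and (2), for large $p$.

\begin{corollary}\label{C:comp}
Under the hypotheses of Theorem \ref{T:compact}, let $Z$ be an irreducible component of the $\gm$-part of the eigenvariety over the whole rigid weight space. Then the closure of $Z$ contains points of characteristic $p$. For every highest weight $\lambda$, including $\lambda=0$, the component $Z$ contains classical points of arbitrarily small slope whose weight is $\lambda$ times a character of finite order.
\end{corollary}

\subsection{Further questions}
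We do not treat small or non-split primes, or weights at which the $|\sT_{\alpha^\vee}|$ differ. In particular our results do not contain those of \cite{RZ}. We bound the variation of $\slp_z$ on a piece but do not prove it constant. For exceptional groups we prove no bound on $\xi$, although the argument of \S\ref{S:count} would give one from the conjectural Galois representations.

\subsection{Structure of the paper}
Section \ref{S:NH} contains the fixed point argument. Section \ref{S:norms} constructs the norms, and Section \ref{S:wall} proves the estimate at a wall. Theorems \ref{T:main} and \ref{T:compact} are proved in Section \ref{S:proof}, and Theorems \ref{T:groups} and \ref{T:siegel} in Section \ref{S:app}.

\subsection{Notations}
We assume $p\ge5$. Let $T_1$ be the pro-$p$ part of $T(\ZZ_p)$. Let $R_0$ be the $\varpi$-adic completion of
$\ZZ_p\llbracket T_1\rrbracket[\sT_y/\varpi,\ \varpi/\sT_{\alpha^\vee},\ p/\varpi^{3p}]$,
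and let $R=R_0[1/\varpi]=\mathcal O(\cW)$. Put $v(r)=\sup\{k:r\in\varpi^kR_0\}$.

Norms are written additively, as valuations $w$. A basis $(e)$ is \emph{orthogonal} if $w(\sum r_ee)=\min(v(r_e)+w(e))$. We write $V^{\ge b}$ and $V^{>b}$ for the balls in $V$, and $\gr V$ for the associated graded module. The class of an element in $\gr V$ is its \emph{symbol}. For a linear map $M$ put $w(M)=\inf_y(w(My)-w(y))$. All points of the apartment $X_*(T)\otimes\RR$ that we use are rational, so the valuations attached to them take discrete sets of values.

\section{A Newton--Hodge decomposition with gaps}\label{S:NH}

In this section every Banach $R$-module comes with an orthogonal decomposition $V=V^\lo\oplus V^\hi$, and all maps are bounded. Triangular factorizations were used for spectral expansions in \cite{Lo1}.

\begin{definition}
Let $\kappa\ge0$. A map $M:V\to V'$ is \emph{$\kappa$-split} if
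\[
M=\mat10l1\mat a00d\mat1u01,\qquad w(l),w(u)\ge1,\qquad w(a^{-1}),w(d)\ge\kappa,
\]
with $a$ invertible.
\end{definition}

For example, an isometric isomorphism whose off-diagonal blocks have valuation at least $1$ is $0$-split.

\begin{lemma}\label{L:compose}
If $M$ is $\kappa$-split and $M'$ is $\kappa'$-split, then $M'M$ is $(\kappa+\kappa')$-split.
\end{lemma}

\begin{proof}
The middle product $\mat1{u'}01\mat10l1$ is $0$-split, say with off-diagonal entries $l''$ and $u''$. Move its triangular factors outwards past the diagonal factors of $M'$ and $M$. This replaces $l''$ and $u''$ by $d'l''a'^{-1}$ and $a^{-1}u''d$, which still have valuation at least $1$.
\end{proof}

\begin{proposition}\label{P:split}
Let $U$ be an endomorphism of $V$, and let $s\in\RR$ be such that $U:(V,w)\to(V,w-s)$ is $1$-split. Then there is an idempotent $\pi$ with the following properties.
\begin{enumerate}
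\item It differs from the projection onto $V^\lo$ by a map of valuation at least $1$.
\item It commutes with every endomorphism which commutes with $U$.
\item $U$ is invertible on $\pi V$, with $w(U^{-1}|_{\pi V})\ge1-s$, and $w(U|_{\ker\pi})\ge1+s$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $w(a^{-1})\ge1-s$ and $w(d)\ge1+s$. We use the usual graph transform. The graphs of maps $\phi:V^\lo\to V^\hi$ and $\phi':V^\hi\to V^\lo$ of valuation at least $1$ are $U$-stable if
\[
\phi=l+d\phi(1+u\phi)^{-1}a^{-1},\qquad \phi'=-u+a^{-1}(1-\phi'l)^{-1}\phi'd .
\]
Both right sides are contractions on the set of maps of valuation at least $1$, so the equations have solutions. Let $\pi$ be the projection onto the first graph along the second. The operator $U$ acts on the graphs through $a(1+u\phi)$ and $(1+l(1-\phi'l)^{-1}\phi')d$. This gives (1) and (3). An off-diagonal block $f$, with respect to $\pi$, of a map commuting with $U$ satisfies $f=UfU^{-1}$ or $f=U^{-1}fU$. Hence $w(f)\ge w(f)+2$ and $f=0$.
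\end{proof}

\section{Overconvergent forms and points of the apartment}\label{S:norms}

\subsection{Filtrations of Iwasawa algebras}
Let $x$ be a point of the apartment, $P_x$ its parahoric subgroup and $P_x^+$ the pro-$p$ radical of $P_x$. We use the Moy--Prasad depth \cite{MP}, for which the root element $u_\beta(c)$ has depth $\beta(x)+v_p(c)$. Depth is invariant under conjugation by $P_x$. It is also invariant under the finite subgroup
\[
\sA=\Hom(Q,\mu_{p-1})
\]
of the adjoint torus, whose character group is $Q/(p-1)Q$. The depth of a commutator is at least the sum of the depths.

For a root $\beta$ let $a_\beta\in(0,1]$ be congruent to $\beta(x)$ modulo $\ZZ$, and put $g_\beta=u_\beta(p^{a_\beta-\beta(x)})$. For $y$ in a basis of $X_*(T)$ put $g_y=y(1+p)$ and $a_y=1$. Let $j$ run over both kinds of indices, in any order. Every element of $P_x^+$ is uniquely a product $\prod g_j^{c_j}$ with $c_j\in\ZZ_p$, and its depth is $\min(a_j+v_p(c_j))$. Put
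\[
X_j=\frac1{p-1}\sum_{c\in\mu_{p-1}}c^{-1}g_j^c\ \in\ (g_j-1)+(g_j-1)^2\ZZ_p\llbracket g_j-1\rrbracket .
\]
The ordered monomials $X^n$ form a topological basis of $\ZZ_p\llbracket P_x^+\rrbracket$. The element $X_\beta$ has weight $\beta$ for $T(\FF_p)$ and for $\sA$. Define
\begin{equation}\label{E:w}
w_x(n)=\sum_j\Bigl(\lfloor n_j/p\rfloor+a_j\bigl(n_j-\lfloor n_j/p\rfloor\bigr)\Bigr).
\end{equation}

Let $\psi(d)=d+(p-2)\max(d-1,0)$. Give $p$ the degree $3p$. For $h\in P_x^+$ of depth $d\le2$, give $h-1$ the degree $\psi(d)$. Let $F^s\subset\ZZ_p\llbracket P_x^+\rrbracket$ be the closed span of the products of such elements of total degree at least $s$. This filtration is multiplicative and stable under $P_x\rtimes\sA$. It is a variant of the filtrations in \cite{La,ST,JN}.

\begin{lemma}\label{L:PBW}
\begin{enumerate}
\item Let $z_j$ and $z_j'$ be the classes of $g_j-1$ and $g_j^p-1$ in degrees $a_j$ and $\psi(1+a_j)$ of the graded ring. Each $z_j'$ is central, and each $[z_i,z_j]$ is a linear combination of the $z_k$. If $a_j=1$, then $z_j$ is central and $z_j^p=z_j'$. Otherwise $z_j^p=0$.
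\item For any ordering, $F^s$ consists of the sums $\sum c_nX^n$ with $3p\,v_p(c_n)+w_x(n)\ge s$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $(h-1)^p\equiv h^p-1$ modulo $p$. Hence $g_j^{p^2}-1$ has degree at least $\min(3p,p\psi(1+a_j))>\psi(2+a_j)$, and $g_j^{p^3}-1$ has degree at least $3p>\psi(4)$. Now let $h$ have depth at least $d$, where $d\le4$, and write it as $\prod g_j^{c_j}$. We find that $h-1\in F^{\psi(d)}$. Its class in that degree is a linear combination of the $z_j$ with $a_j=d$ and the $z_j'$ with $1+a_j=d$.

We have $\psi(d+d')\ge\psi(d)+\psi(d')$ for $d,d'>0$, with strict inequality if $d+d'>1$. Also $\psi(1+a)\ge pa$ for $0<a\le1$, with equality only if $a=1$. These inequalities give (1).

By (1), the graded ring is spanned by the products of a power of the symbol of $p$ with an ordered monomial $\prod z_j^{r_j}z_j'^{k_j}$, where $r_j<p$. This monomial is the class of $X^n$ in degree $w_x(n)$, for $n_j=pk_j+r_j$. The ideals $F^s$ tend to zero. So successive approximation writes every element of $F^s$ as a sum of the kind in (2), and the converse is clear.
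\end{proof}

\subsection{Modules of distributions}
Let $N$ be the unipotent group with roots $\Phi^+$. For an alcove $C$ let $I_C$ be its Iwahori subgroup and $N_C=N(\QQ_p)\cap I_C$. Thus $I=I_{C_0}$, where $C_0$ is defined by $-1<\beta<0$ for $\beta\in\Phi^+$. Inducing $\chi$ from $B(\QQ_p)\cap I_C$ gives the left $I_C\rtimes\sA$-module
\[
\cD_C=\bigl(\ZZ_p\llbracket I_C\rrbracket\,\widehat\otimes_{B\cap I_C}\,R_0(\chi)\bigr)[1/\varpi]=R_0\llbracket N_C\rrbracket[1/\varpi].
\]
Order $\Phi^+$. The elements of $\cD_C$ are the bounded series $\sum r_nX^n$ with $n\in\ZZ_{\ge0}^{\Phi^+}$. For $x$ in the closure of $C$, define $a_\beta\in[0,1]$ by continuity from $C$, and put $w_x(\sum r_nX^n)=\min(v(r_n)+w_x(n))$. Let $\cD_{C,x}$ be the completion. Put
\[
\nu(n)=\sum_\beta n_\beta\beta,\qquad \mu(n)=\sum_\beta\bigl(n_\beta-\lfloor n_\beta/p\rfloor\bigr)\beta .
\]
The monomial $X^n$ has weight $\bar\chi\nu(n)$ for $T(\FF_p)$ and weight $\nu(n)$ for $\sA$. If $x$ and $x+\eta$ lie in the closure of $C$, then
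\begin{equation}\label{E:linear}
w_{x+\eta}(n)=w_x(n)+\pair{\mu(n),\eta}.
\end{equation}
Moreover
\begin{equation}\label{E:munu}
\mu(n)-(1-\tfrac1p)\nu(n)\in\textstyle\sum_{\beta\in\Phi^+}[0,1)\,\beta .
\end{equation}

\begin{proposition}\label{P:inv}
Suppose that $a_\beta>0$ for all $\beta\in\Phi^+$. Then the valuation $w_x$ on $\cD_C$ is independent of the ordering and invariant under $I_C\rtimes\sA$. The elements of $F^s$ raise it by at least $s$.
\end{proposition}

\begin{proof}
The assumption says that $N_C=N(\QQ_p)\cap P_x^+$. In Lemma \ref{L:PBW}, put the positive roots first, the torus next and the negative roots last. The map $\ZZ_p\llbracket P_x^+\rrbracket\to\cD_C$ kills the monomials involving a negative root, and sends each $X_y$ to a scalar of valuation at least $1$. So it sends $F^s$ into $\cD_C^{\ge s}$. Now $F^sX^n\subset F^{s+w_x(n)}$. Every reordering of $X^n$ lies in $F^{w_x(n)}$, as does every conjugate of $X^n$ by $(B\cap I_C)\rtimes\sA$. All the assertions follow.
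\end{proof}

\subsection{Spaces of forms}\label{S:forms}
A finitely generated projective $\ZZ_p\llbracket I_C\rrbracket$-module $H$ is a direct sum of modules $\ZZ_p\llbracket I_C\rrbracket e_\omega$, where $e_\omega$ is the idempotent of a character $\omega$ of $T(\FF_p)$. The \emph{multiplicity} of $\omega$ is $\dim\Hom_{I_C}(H,\omega)$. Put
\[
S_{C,x}(H)=\Hom_{I_C}(H,\cD_{C,x}),\qquad w_x(\phi)=\inf_{h\in H}w_x(\phi(h)),
\]
whenever $w_x$ is $I_C$-invariant. A decomposition of $H$ and an ordering of $\Phi^+$ give an orthogonal basis, which we call a \emph{standard basis}. For each summand of type $\omega$, it contains the $X^n$ with $\bar\chi\nu(n)=\omega$.

Let $Y_K=G(\QQ)\backslash G(\mathbb A)/KK_\infty$, where $K_\infty$ is the product of a maximal compact subgroup of $G(\RR)$ and the identity component of the real points of the split centre. For a compact open subgroup $P\subset G(\QQ_p)$, the cohomology of $Y_{K^pP}$ with coefficients in a $\ZZ_p\llbracket P\rrbracket$-module $V$ is computed by $\Hom_P(H_\bullet,V)$. Here $H_\bullet$ is a bounded complex of finitely generated projective $\ZZ_p\llbracket P\rrbracket$-modules. Up to homotopy it is compatible with restriction and conjugation of $P$, and carries an action of the unramified Hecke algebra. We always replace it by its $\gm$-part. If $G(\RR)$ is compact, it is a single module $H$, the $\gm$-part of completed homology, on which $G(\QQ_p)$ acts.

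\subsection{Hecke operators}
If $N_C\subset N_{C'}$, then $\cD_C\subset\cD_{C'}$, and restriction followed by corestriction gives a map on cochains
\begin{equation}\label{E:theta}
\theta_{C,C'}:\phi\longmapsto\sum_{k\in N_{C'}/N_C}k\circ\phi\circ k^{-1}.
\end{equation}
These maps are transitive. Conjugation by $t(p)$ identifies $I_{C_0+t}$ with $I$, and $\cD_{C_0+t,x+t}$ isometrically with $\cD_{C_0,x}$. For dominant $t$, the composite of $\theta_{C_0,C_0+t}$ with this identification is the usual formula for $U_t$.

By \eqref{E:w}, $\cD_{C_0,x}$ lies between the modules $\cD^r$ of \cite{JN} with $r=|\varpi|^{1/p}$ and $r=|\varpi|$. A strictly dominant $t(p)$ maps the larger of these into the smaller. So all three have the same finite slope cohomology, and give the same eigenvariety.

\section{Crossing a wall}\label{S:wall}

\subsection{A missing weight}
Write $u^+(c)=\mat1c01$ and $u^-(c)=\mat10c1$. Fix a root $\gamma\in\Phi^+$. Since $\gamma$ is primitive in $Q$, the character $\gamma:\sA\to\mu_{p-1}$ is onto. Let $a\in\sA$ act on $\SL_2$ through conjugation by $\mat{\gamma(a)}001$.

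\begin{lemma}\label{L:missing}
Let $V$ be an $\FF_p[\SL_2(\FF_p)\rtimes\sA]$-module generated by a vector $v_0$ of $\sA$-weight $\eta$. Suppose that
\[
(u^+(1)-1)^iv_0=(u^-(1)-1)^jv_0=0,\qquad i+j=p-1 .
\]
Then $\eta+i\gamma$ is not an $\sA$-weight of $V$.
\end{lemma}

\begin{proof}
We may assume $i,j\ge1$ and, after twisting, $\eta=0$. Then $V$ is a module over $\SL_2(\FF_p)\rtimes\FF_p^\times=\GL_2(\FF_p)$. The modules
\[
M=\Sym^{p-1}\otimes\Sym^b\otimes{\det}^k,\qquad 0\le b\le p-1,
\]
are injective. Every simple module embeds in one of them, by adjunction from the multiplication $\Sym^{p-1-b}\otimes\Sym^b\to\Sym^{p-1}$. So $V$ embeds in a sum of such modules, and we may assume $V\subset M$.

Regard $M$ as an algebraic representation of $\SL_2$, with Lie algebra generators $e,f,h$. Its weights lie in $[2-2p,2p-2]$. It is free over $\FF_p[e]/e^p$ because $\Sym^{p-1}$ is, so $\ker e^i=e^{p-i}M$. Therefore a nonzero weight vector killed by $e^i$ has weight at least $2-2i$. Likewise one killed by $f^j$ has weight at most $2j-2$.

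The weights of the components of $v_0$ are congruent modulo $2(p-1)$. The lowest component is killed by $e^i$ and the highest by $f^j$. Hence $v_0$ has a single weight $n\in[2-2i,2j-2]$.

The $\mathfrak{sl}_2$-module generated by $v_0$ has its weights strictly between $n-2j$ and $n+2i$, so $f^{p-1}$ kills it. For divided powers we have $[e,f^{(p)}]=f^{(p-1)}(h+1)$, and it follows that $e^if^{(p)}v_0=0$. Since $n-2p<2-2i$, we get $f^{(p)}v_0=0$. Thus $f^{(k)}v_0=0$ for all $k\ge j$. By symmetry $e^{(k)}v_0=0$ for all $k\ge i$. So the algebraic subrepresentation generated by $v_0$ has only weights $n+2k$ with $-j<k<i$. On such a weight space $\sA$ acts by $k\gamma$, and $k\not\equiv i\pmod{p-1}$.
\end{proof}

\subsection{The estimate at a wall}
Fix a strictly dominant $t$, and put
\[
h_t=\sum_{\beta\in\Phi^+}\pair{\beta,t},\qquad \sigma(n)=\pair{\mu(n),t}.
\]
Let $x$ lie on exactly one wall, with $\gamma(x)\in\ZZ$. Let $C^\pm$ be the two adjacent alcoves and $\eps>0$ a rational number, with $x\pm\eps t\in C^\pm$. Put $P=P_x$, $I^\pm=I_{C^\pm}$ and $J=I^+\cap I^-=T(\ZZ_p)P_x^+$. The homomorphism $\SL_2(\ZZ_p)\to P$ with $u^\pm(c)\mapsto u_{\pm\gamma}(p^{\mp\gamma(x)}c)$ is onto $P/J$. Put $\Gamma=\SL_2(\ZZ_p)\rtimes\sA$. Order $\Phi^+$ with $\gamma$ first.

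On the side of $C^-$ we have $a_\gamma=1$, so Proposition \ref{P:inv} applies to $\cD=\cD_{C^-,x}$. On the side of $C^+$ we have $a_\gamma=0$. Write $X$ and $X'$ for the elements $X_\gamma$ of $C^+$ and $C^-$, so that $X^p\equiv X'$ modulo $p$. Both $(X^i)_{0\le i<p}$ and $(u^+(c))_{0\le c<p}$ are bases of $\ZZ_p\llbracket X\rrbracket$ over $\ZZ_p\llbracket X'\rrbracket$. So $\Ind_J^{I^+}\cD$ has the orthogonal basis $X^iX'^kX^{n'}$, where $i<p$ and $n'_\gamma=0$. This element has valuation $k+w_x(n')$, and
\begin{equation}\label{E:plus}
w_x\bigl(X^{pk+i}X^{n'}-X^iX'^kX^{n'}\bigr)\ge k+w_x(n')+2 .
\end{equation}
Hence $\cD_{C^+,x}=\Ind_J^{I^+}\cD$ isometrically, and its valuation is invariant too. Put
\[
\cV^-=\Ind_{I^-}^P\cD,\qquad \cV^+=\Ind_{I^+}^P\cD_{C^+,x}=\Ind_J^P\cD .
\]
Under Frobenius reciprocity, $\theta_{C^-,C^+}$ is induced by the $P\rtimes\sA$-equivariant isometry
\[
\theta:\cV^-\to\cV^+,\qquad g\otimes y\longmapsto\sum_{c=0}^{p-1}gu^-(c)\otimes u^-(-c)y .
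\]
The valuation $w_{x+\eps t}$ is defined on $\cV^+$, and $w_{x-\eps t}$ on the dense submodule $\Ind_{I^-}^P\cD_{C^-,x-\eps t}$ of $\cV^-$. Both are $P\rtimes\sA$-invariant. For $s,b\in\RR$ define
\begin{align*}
\Lambda_b^-&=\{y\in\cV^-: w_x(y)\ge b,\ w_{x-\eps t}(y)\ge b-\eps(s+2h_t)\},\\
\Lambda_b^+&=\{y\in\cV^+: w_x(y)\ge b,\ w_{x+\eps t}(y)\ge b+\eps s\}.
\end{align*}
In the rest of this subsection, balls and symbols refer to $w_x$.

\begin{proposition}\label{P:wall}
If $p$ is large in terms of $x$ and the root datum, then for all $s$ and $b$,
\[
(\cV^+)^{\ge b+1}\subset\theta(\Lambda_b^-)+\Lambda_b^+ .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: restriction to a line of weights.}
For $\ell\in Q/\ZZ\gamma$, let $\cD_\ell\subset\cD$ be the closed span of the $X^n$ with $\nu(n)\in\ell$. We claim that if $k\in\SL_2(\ZZ_p)$ maps into $I^-$, then
\begin{equation}\label{E:line}
k\,\cD_\ell^{\ge b}\subset\cD_\ell^{\ge b}+\cD^{\ge b+2}.
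\end{equation}
Let $rX^{n'}$ be a nonzero term of $kX^n$. Since $k$ commutes with $\ker\gamma\subset\sA$, we have $\nu(n)-\nu(n')\in\ZZ\gamma+(p-1)Q$. Fix, independently of $p$, a finite symmetric set of rational vectors $\eta$ spanning $\gamma^\perp$ such that each $x+\eta$ lies in the facet of $x$. Suppose that $\nu(n)-\nu(n')\notin\ZZ\gamma$. Then its pairing with some $\eta$ is at least a fixed positive multiple of $p-1$. By \eqref{E:munu}, $\pair{\mu(n)-\mu(n'),\eta}\ge2$ for large $p$. As $k$ preserves $w_{x+\eta}$, formula \eqref{E:linear} gives $w_x(rX^{n'})\ge w_x(X^n)+2$. This proves \eqref{E:line}.

Choose representatives $g\in\SL_2(\ZZ_p)$ for $P/J$. By \eqref{E:line},
\[
\cM=\bigoplus_g\,g\otimes\bigl(\cD_\ell^{\ge b}/\cD_\ell^{\ge b+2}\bigr)
\]
is a $\Gamma$-submodule of $(\cV^+)^{\ge b}/(\cV^+)^{\ge b+2}$. It is killed by $p$, and its $\sA$-weights lie in the image of $\ell$.

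Let $\nu_1$ be the first element of $\ell$, in the direction of $\gamma$, with $(1-\frac1p)\pair{\nu_1,t}\ge s$. Call a term $rX^n\in\cD_{C^-}$ \emph{low} if $\nu(n)\in\nu_1-\ZZ_{\ge0}\gamma$. Call a term $rX^n\in\cD_{C^+}$ \emph{high} if $\nu(n)\in\nu_1+\ZZ_{\ge0}\gamma$. By \eqref{E:munu}, low terms have $\sigma(n)\le s+2h_t$ and high terms have $\sigma(n)\ge s$. So those of valuation at least $b$ lie in $\Lambda_b^-$ and $\Lambda_b^+$ respectively. By \eqref{E:plus} and \eqref{E:line}, these high terms and the images under $\theta$ of these low terms define elements of $\cM$. Let $\cC$ be the quotient of $\cM$ by the $\Gamma$-submodule which they generate.

\emph{Step 2: $\nu_1$ is not an $\sA$-weight of $\cC$.}
It suffices to prove this for the quotient of $\bigoplus_gg\otimes\gr\cD_\ell$ by the $\Gamma$-submodule generated by the symbols of all high terms and of the images of all low terms. Here $\Gamma$ acts through $\SL_2(\FF_p)\rtimes\sA$.

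Let $z$ be the symbol of $X'$. Let $\lambda\in\gr R$ be the symbol of $\sT_{\gamma^\vee}$, which is a unit of degree $1$. The module $\gr\cD_\ell$ is free over $(\gr R)[z]$ on the monomials
\[
m=\prod_{\beta\in\Phi^+\setminus\{\gamma\}}z_\beta^{r_\beta}z_\beta'^{k_\beta},\qquad r_\beta<p,\qquad \nu(m)=\sum(pk_\beta+r_\beta)\beta\in\ell .
\]
Filter it by the pairs $(\sum r_\beta,\pair{\nu(m),t})$, which are well ordered lexicographically.

Conjugation by $u^-(-c)$ sends $\mat0100$ to $\mat c1{-c^2}{-c}$. So it sends the central operator $z$ on $\gr\cD$ to $z+c\lambda$. For $\beta\neq\pm\gamma$, it adds to $z_\beta$ a combination of the $z_{\beta-i\gamma}$ with $i>0$, and similarly for $z'_\beta$. Substitute these expressions in $m$, and reorder with the negative roots on the right, where they act as zero. By Lemma \ref{L:PBW}(1), each commutator lowers the number of factors $z_\beta$ with $\beta\ne\pm\gamma$. Each remaining nonzero term, other than $m$, has smaller $\pair{\nu,t}$. Therefore, modulo earlier steps of the filtration,
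\begin{equation}\label{E:grtheta}
\theta\bigl(f(z)m\bigr)\equiv\sum_{c\in\FF_p}u^-(c)\otimes f(z+c\lambda)\,m\qquad\text{for }f\in(\gr R)[z].
\end{equation}
We may thus treat one monomial $m$ at a time.

Define $n_0\in\ZZ$ by $\nu(m)+n_0\gamma=\nu_1$. Filter $\bigoplus_gg\otimes(\gr R)[z]m$ by powers of $z$. The $k$-th layer is generated over $(\gr R)[\Gamma]$ by $v_k=1\otimes z^km$. The high terms kill the whole $k$-th step of this filtration if $pk\ge n_0$. In general they give the relations
\begin{equation}\label{E:rel1}
(u^+(1)-1)^iv_k=0\qquad\text{if }pk+i\ge n_0,\ \ 0\le i<p .
\end{equation}
Now apply \eqref{E:grtheta} to $f=(z^p-\lambda^{p-1}z)^kz^j$, where $0\le j<p$ and $pk+j\le n_0$. The first factor is invariant under $z\mapsto z+c\lambda$, and is a unit times $z^k$ modulo $z^{k+1}$. So in the $k$-th layer we obtain $\sum_cc^ju^-(c)v_k=0$. The elements $\sum_cc^ju^-(c)$ with $j\le i$ span the ideal generated by $(u^-(1)-1)^{p-1-i}$ in the group algebra of $u^-(\FF_p)$. Hence
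\begin{equation}\label{E:rel2}
(u^-(1)-1)^{p-1-i}v_k=0\qquad\text{if }pk+i\le n_0,\ \ 0\le i<p .
\end{equation}
A layer therefore vanishes in the quotient unless $i=n_0-pk$ lies in $[1,p-2]$. In that case Lemma \ref{L:missing} applies to every multiple of $v_k$. The missing weight is $\nu(m)+(k+i)\gamma$, which is congruent to $\nu_1$ modulo $(p-1)Q$.

\emph{Step 3: conclusion.}
The operator $X$ raises $\sA$-weights by $\gamma$. The weights of $\cC$ lie in one coset of a cyclic group of order $p-1$ generated by $\gamma$, and one element of this coset is missing. Hence $X^p=0$ on $\cC$, so $u^+(p)$ acts trivially on $\cC$. The closed normal subgroup of $\SL_2(\ZZ_p)$ generated by $u^+(p)$ is the first congruence subgroup. In particular $k=g\gamma^\vee(1+p)g^{-1}$ acts trivially on $\cC$.

The symbol of $\gamma^\vee(1+p)-1$ is central. So for $y\in\cD_\ell^{\ge b}$ we have
\[
(k-1)(g\otimes y)\equiv\sT_{\gamma^\vee}\cdot(g\otimes y)\pmod{(\cV^+)^{>b+1}} .
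\]
Since $\sT_{\gamma^\vee}/\varpi\in R_0^\times$, varying $g$, $y$ and $\ell$ gives
\[
(\cV^+)^{\ge b+1}\subset\theta(\Lambda_b^-)+\Lambda_b^++(\cV^+)^{>b+1}.
\]
The modules $\Lambda_b^\pm$ are complete and decrease to zero as $b$ grows, and $w_x$ is discrete. Successive approximation finishes the proof.
\end{proof}

Put $\Delta=2h_t+2/\eps$. We split a standard basis into a part $\lo$, where $\sigma(n)<s$, and a part $\hi$, where $\sigma(n)\geq s$.

\begin{corollary}\label{C:wall}
Let $p$ be as in Proposition \ref{P:wall} and let $H$ be a finitely generated projective $\ZZ_p\llbracket P\rrbracket$-module. Each $\omega$ has the same multiplicity in $H|_{I^-}$ and in $H|_{I^+}$. Suppose that $|\sigma(n)-s|\ge\Delta$ on their standard bases. Then the block
\[
\theta_{\lo}:S_{C^-,x}(H)^\lo\longrightarrow S_{C^+,x}(H)^\lo
\]
of $\theta$ is invertible, and $w_x(\theta_\lo^{-1})\ge-1$.
\end{corollary}

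\begin{proof}
The principal series $\Ind_{I^\pm}^P\omega$ have the same Brauer character, and $\Hom_P(H,-)$ is exact. This gives the first assertion. In particular the source and target of $\theta_\lo$ are free of the same finite rank.

The module $H$ is a summand of a free one and the $\Lambda_b^\pm$ are $P$-stable, so Proposition \ref{P:wall} holds after applying $\Hom_P(H,-)$. Let $y$ lie in the target of $\theta_\lo$, with $w_x(y)=b+1$. Write $y=\theta y'+y''$, where $y'$ and $y''$ take values in $\Lambda_b^-$ and $\Lambda_b^+$. By \eqref{E:linear},
\[
w_x(y'^{\hi})\ge b+\eps(\Delta-2h_t)=b+2,\qquad w_x(y''^{\lo})\ge b+\eps\Delta\ge b+2 .
\]
So $w_x(y-\theta_\lo y'^{\lo})\ge b+2$, while $w_x(y'^{\lo})\ge b$. By iteration, $y$ has a preimage of valuation at least $b$. A surjection between free $R$-modules of the same finite rank is bijective.
\end{proof}

\section{Proof of the main theorems}\label{S:proof}

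\subsection{A path in the apartment}\label{S:path}
Choose $x_0\in C_0$ such that the segment from $x_0$ to $x_0+t$ meets the walls one at a time. We impose the same condition for a finite generating set of the dominant monoid, and for strictly dominant $t_1,\dots,t_r$ forming a basis of $X_*(T)\otimes\QQ$. When $G(\RR)$ is compact, put $S=S_{C_0,x_0}(H)$. By \eqref{E:theta} and \S\ref{S:wall}, all the operators $U_{t'}$ with $t'$ dominant act on $S$ with valuation at least $0$.

Let $C_0,\dots,C_n=C_0+t$ be the alcoves met by the segment. Choose points $x_i\in C_i$ on it, with $x_n=x_0+t$. Choose $\eps$ with $x_i\pm\eps t\in C_i$ for all $i$. These choices do not depend on $p$, and we take $p$ so large that Proposition \ref{P:wall} holds at the $n$ crossing points.

Put $\mathcal L=(1-\frac1p)\pair{\Sigma,t}$ and $D=\Delta+h_t$. Call $s\in\RR$ a \emph{cut} if its distance from $\mathcal L$ is at least $D$. The connected components of the complement of the set of cuts are the \emph{bands}.

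\begin{lemma}\label{L:bands}
If $p>2D\xi+2$, then every band has length at most $2D\xi$.
\end{lemma}

\begin{proof}
The character $\bar\chi\nu$ determines $\pair{\nu,t}$ modulo $p-1$. So any $\xi+1$ elements of $\mathcal L$ span an interval of length at least $(p-1)^2/p>2D\xi$. Consecutive elements of $\mathcal L$ in one band differ by less than $2D$. Hence a band contains at most $\xi$ of them.
\end{proof}

\subsection{Groups compact at infinity}

\begin{proposition}\label{P:Usplit}
Let $G(\RR)$ be compact, let $s$ be a cut, and fix a standard basis of $S$. Then $U_t:(S,w_{x_0})\to(S,w_{x_0}-s)$ is $1$-split.
\end{proposition}

\begin{proof}
In every alcove the standard basis vectors have $\nu(n)\in\Sigma$. By \eqref{E:munu} they satisfy $|\sigma(n)-s|\ge\Delta$. Give the space at the point $x_0+\tau t$ the valuation $w_{x_0+\tau t}-\tau s$. Then $U_t$ is a composite of changes of standard basis at the points $x_i$, and of $n\ge1$ maps
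\[
S_{C_{i-1},x_{i-1}}(H)\longrightarrow S_{C_i,x_i}(H)
\]
written in bases adapted to the wall as in \S\ref{S:wall}.

Two standard bases at $x_i$ are both orthogonal for $w_{x_i+\eps t}$ and for $w_{x_i-\eps t}$. By \eqref{E:linear}, the off-diagonal blocks of the change of basis have valuation at least $2\eps\Delta$. So the change of basis is $0$-split.

A map across a wall has the form $D_2\theta D_1$, where $D_1$ and $D_2$ are the inclusions on the two sides. These are diagonal, and \eqref{E:linear} gives $w(D_j^\hi)\ge\eps\Delta$ and $w((D_j^\lo)^{-1})\ge\eps\Delta$. All blocks of $\theta$ have valuation at least $0$. In the triangular factorization of $D_2\theta D_1$, each of $a^{-1},l,u,d$ has two such diagonal factors and involves $\theta_\lo^{-1}$ at most once. By Corollary \ref{C:wall}, each has valuation at least $2\eps\Delta-1\ge1$. Now apply Lemma \ref{L:compose}.
\end{proof}

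\begin{proof}[Proof of Theorem \ref{T:compact}]
Apply Propositions \ref{P:Usplit} and \ref{P:split} to each $t_i$ and each of its cuts $s$, using one standard basis of $S$. We obtain idempotents $\pi_{i,s}$. They commute with the Hecke operators, and hence with each other. Modulo valuation $1$, the idempotent $\pi_{i,s}$ is the projection onto the basis vectors with $(1-\frac1p)\pair{\nu(n),t_i}<s$. An idempotent of positive valuation is zero. So the $\pi_{i,s}$ satisfy every Boolean relation that these coordinate projections satisfy.

Put $\nu,\nu'\in\Sigma$ in the same class $\gc$ if, for each $i$, they give elements of the same band $(s_i,s_i')$ for $t_i$. By Lemma \ref{L:bands} the classes are finite, of diameter at most a constant times $\xi$. Put
\[
\pi_\gc=\prod_i(\pi_{i,s_i'}-\pi_{i,s_i}),\qquad S_\gc=\pi_\gc S .
\]
The $\pi_\gc$ are orthogonal idempotents of valuation at least $0$. Each is congruent, and hence conjugate, to the projection onto the basis vectors with $\nu(n)\in\gc$. This gives (2).

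For a cut $s$ of $t_1$, the idempotent $\pi_{1,s}$ is the finite sum of the $\pi_\gc$ with $\gc$ below $s$. Given $y\in S$, we have $w(y-\pi_{1,s}y)\ge w(y)+1$ for large $s$. Since $(1-\pi_{1,s'})(1-\pi_{1,s})=1-\pi_{1,s'}$ for $s'>s$, iteration shows that $\pi_{1,s}y\to y$. Thus $y=\sum\pi_\gc y$ and $w(y)=\min w(\pi_\gc y)$, which is (1).

The operator $U_{t_1}$ is invertible on $S_\gc$, and every $U_t$ divides one of its powers. The bounds in Proposition \ref{P:split}(3) persist at every point of $\cW$. So $\slp_z(t_i)\in(s_i,s_i')$ on $\cX_\gc$ for all $i$, which gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:comp}]
The component $Z$ has dimension $r$, and its image in its weight polydisc is Zariski open \cite[\S6.4]{Ch1}. So $Z$ meets some $\cX_\gc$, and contains an irreducible component of the characteristic zero part of $\cX_\gc$. The characteristic zero part of $\cW$ is the product of a half-open annulus and the tube of the complement of a hyperplane arrangement. It is irreducible and dense in $\cW$. By finiteness, $Z\cap\cX_\gc$ maps onto it, and the closure of $Z\cap\cX_\gc$ maps onto $\cW$.

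For $p>|\Phi^+|$ some linear form on $X_*(T)/p$ is nonzero on every coroot. So $\cW$ contains weights $\lambda\chi_0$ with $\chi_0$ of arbitrarily large finite order. Since $\slp_z$ is bounded on $\cX_\gc$, the points of $Z\cap\cX_\gc$ above these weights have $v_p(U_t)\to0$. They are eventually classical by the small slope criterion \cite[\S3.9]{Lo2}.
\end{proof}

\subsection{Arbitrary reductive groups}

\begin{lemma}\label{L:finite}
Let $\mathcal Y$ be a Zariski closed subspace of an eigenvariety over $\cW$, or over its characteristic zero part. Let $t$ be strictly dominant. Suppose that $\slp_z(t)$ avoids neighbourhoods of $s$ and $s'$ on $\mathcal Y$. Then the locus $s<\slp_z(t)<s'$ is open and closed in $\mathcal Y$, and finite over the base.
\end{lemma}

\begin{proof}
The locus is open and closed by continuity. The eigenvariety is finite over a Fredholm hypersurface for $U_t$, which is locally quasi-finite and partially proper over weight space \cite{JN}. Over an affinoid our locus is quasi-compact, because $U_t^{-1}$ is bounded on it. It is therefore proper and quasi-finite over the base, hence finite.
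\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $P_i$ be the parahoric of the $i$-th crossing point, and let $H_{i,\bullet}$ be a minimal model over $\ZZ_p\llbracket P_i\rrbracket$ of the complex in \S\ref{S:forms}.

We first show that only characters in $\Xi$ occur in the restrictions of its terms to $I^\pm$. Suppose that $\omega$ occurs. By minimality, $H^q(Y_{K^pP_i},L)_\gm\ne0$ for some $q$ and some constituent $L$ of $\Ind_{I^\pm}^{P_i}\omega$. Choose such a pair with $q$ minimal. A mod $p$ principal series of a finite group of semisimple rank one has length two, and each constituent embeds in the induction from one of the two opposite Borel subgroups. By the long exact sequence, $H^q(Y_{K^pI^\pm},\omega)_\gm\ne0$ for one of the signs. So $\omega\in\Xi$.

The complexes $H_{i,\bullet}$ and $H_{i+1,\bullet}$ are homotopy equivalent over $I_{C_i}$. So are $H_{n,\bullet}$ and $H_{1,\bullet}$, after conjugation by $t(p)$. Together with Corollary \ref{C:wall}, this shows that the alternating sum of the multiplicities of $\omega$ is independent of $i$ and of the side of the wall. We can therefore make the multiplicities in each degree independent of $i$, by adding two-term complexes given by the identity of $\ZZ_p\llbracket I^\pm\rrbracket e_\omega$ with $\omega\in\Xi$. We add the same ones on both sides of each wall.

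A homotopy equivalence between such complexes with isomorphic terms is homotopic to an isomorphism. Indeed it is an isomorphism on the minimal parts, and the contractible parts have equal multiplicities. On the added summands, extend $\theta$ by
\[
X^n\longmapsto\varpi^{\,n_\gamma-\lfloor n_\gamma/p\rfloor}X^n .
\]
This is a diagonal chain map, and it is an isometry at the wall by \eqref{E:w}.

Composing all these maps gives a compact chain endomorphism which induces $U_t$ on cohomology. The proof of Proposition \ref{P:Usplit} applies to it in each degree. By Proposition \ref{P:split}, no $\slp_z(t)$ is at distance less than $1$ from a cut. Lemmas \ref{L:bands} and \ref{L:finite} now give the theorem, with one piece for each band.
\end{proof}

\section{Application to classical groups and Siegel modular forms}\label{S:app}

\subsection{Counting tame characters}\label{S:count}
The next lemma is a coarse form of weight elimination. Its proof is the standard comparison of two Kisin lattices.

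\begin{lemma}\label{L:kisin}
Let $\bar\rho$ be a semisimple $n$-dimensional representation of $\mathrm{Gal}(\bar\QQ_p/\QQ_p)$ over $\bar\FF_p$, and let $h\ge0$ be an integer. There is a set $\Theta$ of at most $n(2h+1)$ characters of inertia with the following property. Let $\rho$ be potentially semistable with Hodge--Tate weights in $[0,h]$ and semisimplified reduction $\bar\rho$. If the inertial type of $\rho$ is a sum of characters of order dividing $p-1$, then these characters lie in $\Theta$.
\end{lemma}

\begin{proof}
The representation $\rho$ is semistable over $L=\QQ_p((-p)^{1/(p-1)})$. A stable lattice has a Kisin module $\mathfrak M$ of height at most $h$ for $u^{p-1}+p$ \cite{Ki}. It carries descent data for $\mathrm{Gal}(L/\QQ_p)$, and the action on $\mathfrak M/u$ gives the inertial type, up to a duality fixed by conventions \cite[\S4.6]{EG}. Reduce $\mathfrak M$ and take graded pieces for a Jordan--H\"older filtration. We obtain a $\mathrm{Gal}(L/\QQ_p)$-stable lattice $\mathfrak N$ in the \'etale $\varphi$-module of $\bar\rho$, with the same characters modulo $u$, such that
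\[
u^{(p-1)h}\mathfrak N\subset\varphi^*\mathfrak N\subset\mathfrak N .
\]
Let $\mathfrak N'$ be another such lattice, and let $k$ be minimal with $u^k\mathfrak N\subset\mathfrak N'$. Then $pk$ is the minimal exponent for $\varphi^*\mathfrak N$ and $\varphi^*\mathfrak N'$. The displayed inclusions give $pk\le k+(p-1)h$, so $k\le h$. By symmetry, $\mathfrak N/u\mathfrak N$ is a subquotient of $u^{-h}\mathfrak N'/u^{h+1}\mathfrak N'$. Fixing $\mathfrak N'$ gives the result.
\end{proof}

We use the endoscopic classification \cite{Ar,KMSW,Ta} for generic parameters. The results on which it was conditional are now supplied by \cite{AGIKMS,HD}. We also use that the local correspondence respects cuspidal supports \cite{DHKM}.

\begin{proof}[Proof of Theorem \ref{T:groups}]
In cases (1) and (2), fix a highest weight $\lambda$ whose infinitesimal character has, in the standard representation of the dual group, eigenvalues differing pairwise by at least $2$. Suppose that $\omega$ occurs in $H|_I$. Then $\omega$ is a subquotient of the reduction of a lattice in $V_\lambda\otimes\omega'$, where $\omega'$ is the Teichm\"uller lift of $\omega\lambda^{-1}$. Since $H$ is projective, there is an automorphic representation $\pi$ of weight $\lambda$ and tame character $\omega'$ which belongs to $\gm$. Its component at $p$ is a subquotient of a principal series with that tame character.

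By the choice of $\lambda$, the parameter of $\pi$ is generic. Its cuspidal constituents are, up to twist, regular algebraic and self-dual or conjugate self-dual. Their Galois representations are de Rham with the expected weights, and satisfy local-global compatibility at $p$ up to semisimplification \cite{BLGGT}. The reduction of their sum is determined by $\gm$, up to conjugating the coefficients, and this conjugation does not affect the inertial types in question. After a fixed twist, Lemma \ref{L:kisin} applies at each place above $p$ with $h$ depending only on $\lambda$. It leaves a bounded number of possibilities for each coordinate of $\omega'$, and so bounds $\xi$.

In case (3), suppose that $H^*(Y_{K^pI},\omega)_\gm\ne0$. In characteristic zero, the induction of $\omega$ from $I$ to $G(\ZZ_p)$ is a sum of Schneider--Zink types, all with the inertial characters given by $\omega$. So $\gm$ occurs in the cohomology with coefficients in a lattice in one of them. Under our hypotheses on $F$ and $\gm$, the main theorem of Hevesi \cite{He} says that, modulo a nilpotent ideal, the Galois representation over the corresponding Hecke algebra factors at each place above $p$ through the potentially semistable deformation ring of this inertial type and of weights $0,\dots,n-1$. That ring is $p$-torsion free and is now nonzero. So $\bar\rho_\gm$ has such a lift, and Lemma \ref{L:kisin} again bounds $\xi$.
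\end{proof}

\subsection{Siegel modular eigenvarieties}
Let $G=\Sp_{2g}$ over $\QQ$. By the cuspidal Siegel eigenvariety $\cX^{\mathrm{cusp}}$ we mean the Zariski closure, in the rigid eigenvariety of $G$, of the points attached to cuspidal representations $\pi$ which are unramified at $p$ and cohomological of regular algebraic weight. The proof below uses only this density and finiteness over a Fredholm hypersurface, so it applies equally to the construction in \cite{AIP1}. It follows the interpolation method of Chenevier \cite{Ch2}, combined with base change as in \cite{RZ}.

\begin{proof}[Proof of Theorem \ref{T:siegel}]
Only finitely many $\gm$ occur, so we may fix one. Choose distinct primes $d,d'$, prime to the level, such that $p$ splits completely in $F=\QQ(\sqrt d,\sqrt{-d'})$. Let $G'$ be the restriction of scalars of the unitary group in $2g+1$ variables for $F/\QQ(\sqrt d)$ which is the trivial pure inner form at all finite places, and the same definite form at the two real places. Then $G'(\QQ_p)=\GL_{2g+1}(\QQ_p)^2$.

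Let $\pi$ be as above. Its weight is regular, so its parameter is a sum of distinct cuspidal representations of orthogonal type \cite{Ar}. These remain cuspidal and distinct over $F$, because every quadratic subfield of $F$ ramifies at a prime where $\pi$ does not. They form a generic parameter for $G'$. Choose the generic member of the local packet at each finite place. The two real places contribute the same character of order at most two to the multiplicity formula \cite[Theorem 1.7.1]{KMSW}. So we obtain an automorphic representation $\pi'$ of $G'$.

At each bad prime the $\pi$ lie in finitely many Bernstein components. Hence so do the $\pi'$, which therefore have a common tame level. They belong to a maximal ideal $\gm'$ determined by $\gm$. Each $\pi'_p$ is unramified and generic, so every ordering of its Satake parameters occurs in its Iwahori invariants.

The inclusion of dual tori gives a map $\phi:X_*(T')\to X_*(T)$. It sends each coroot to a coroot or twice a coroot, and it sends a strictly dominant $t'$ to a strictly dominant $t=\phi(t')$. The weight of $\pi'$ is $j(\chi)$, where $\chi$ is the weight of $\pi$, and $j$ is pullback along $\phi$ followed by a fixed algebraic twist. So $j$ maps the regular boundary of $G$ into that of $G'$, and preserves $|\varpi|$. The normalized eigenvalue of $U_t$ is determined by the ordered Satake parameter and the infinitesimal character, both of which pull back along $\phi$. Hence it is an eigenvalue of $U_{t'}$ on $\pi'$.

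Let $\mathcal F$ be the characteristic power series of $U_{t'}$ on the $\gm'$-part, over the whole weight space of $G'$. The analytic function $\mathcal F(j(\chi),U_t^{-1})$ vanishes on a Zariski dense subset of the $\gm$-part of $\cX^{\mathrm{cusp}}$, and so at all of its points. By Theorem \ref{T:groups}(1), Lemma \ref{L:bands} and Proposition \ref{P:Usplit} apply to $G'$ once $p$ exceeds a constant depending only on $g$. Thus, over the regular boundary, $\slp_z(t)$ stays at distance at least $1$ from the cuts for $G'$, and the bands are bounded. Lemma \ref{L:finite} completes the proof.
\end{proof}

\end{document}
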